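# Gaussian Fluctuations for Riesz Gases at Every Temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ particles in $\mathbb R^d$ with Riesz repulsion $|x|^{-s}$ and a confining potential, at an arbitrary fixed temperature. In dimension two, for every $0<s<1$, we prove a central limit theorem for smooth linear statistics, with a rate in total variation. Consequently the potential generated by the gas converges to a fractional Gaussian field. Nothing is assumed about phase transitions. Besides regularity, we only require the critical points of the equilibrium density to be nondegenerate, as they are for the harmonic trap.

Under the same condition we determine the variance up to logarithmic factors when $s=1$, which covers the planar electron gas and the three-dimensional Coulomb gas. For larger $s<d$ we gain a power of $N$ over the known bounds. The proof uses no expansion of the free energy. It consists in cutting out a piece of the gas, moving it along a flow that preserves the equilibrium measure, and gluing it into an independent sample.

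## 1. Introduction

Let $d\ge2$ and $\beta>0$. The Riesz gas is the probability measure on $(\mathbb R^d)^N$ given by

$$d\mathbb P_{N,\beta}=\frac1{Z_{N,\beta}}\exp\big(-\beta N^{-s/d}\mathcal H_N\big)\,dx_1\cdots dx_N, \tag{1.1}$$

where

$$\mathcal H_N=\frac12\sum_{i\ne j}g(x_i-x_j)+N\sum_{i=1}^NV(x_i),\qquad g(x)=\frac1s|x|^{-s}. \tag{1.2}$$

We work throughout in the Coulomb and super-Coulomb range

$$d-2\le s<d,\qquad s>0, \tag{1.3}$$

and we set

$$\alpha=\frac{d-s}2\in(0,1],\qquad \kappa=\min\Big(\alpha,\frac12\Big). \tag{1.4}$$

The kernel $g$ is a multiple of the Green function of $(-\Delta)^\alpha$. With the normalization (1.1), energy and entropy are comparable at the microscopic scale $N^{-1/d}$. The gas is expected to freeze when $\beta$ is large, see [Le22] for a review and [Ma15] for simulations in the plane.

### 1.1. The equilibrium measure

The empirical measure converges to the probability measure $\mu_V$ that minimizes $\frac12\iint g(x-y)\,d\mu\,d\mu+\int V\,d\mu$. Its support $\Sigma$ is compact. When $\mu_V$ has a bounded density, also denoted $\mu_V$, there is a constant $c_V$ such that the continuous function

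$$\zeta_V=g*\mu_V+V-c_V \tag{1.5}$$

is nonnegative and vanishes on $\Sigma$. We study the fluctuations

$$\mathrm{Fluct}(\varphi)=\sum_{i=1}^N\varphi(x_i)-N\int\varphi\,d\mu_V. \tag{1.6}$$

### 1.2. Goal of the paper

For smooth $\varphi$, one expects (1.6) to be asymptotically Gaussian, with variance of order $N^{s/d}$. For logarithmic interactions this is known at all temperatures on the line [Jo98] and in the plane [LS18, BBNY19], following [AHM15] in the determinantal case. On the circle, Boursier [Bo21] proved it for $0<s<1$, using a convexity property specific to dimension one. Different temperature regimes are studied in [BL26], for the planar log gas at small $\beta$, and in [DGR26], in the mean-field scaling.

For $s>0$ and $d\ge2$, the closest works are those of Serfaty [Se23] on Coulomb gases and of Peilen and Serfaty [PS25] on super-Coulombic gases. Both rest on local laws (see also [AS21]) and bound (1.6) by $N^{s/d}$, which is the square of the expected standard deviation. Both also contain a conditional central limit theorem, with two hypotheses:

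- the infinite-volume free energy depends smoothly on the temperature, which excludes phase transitions;
- a free energy expansion holds with a sufficiently small error.

In dimension two, [PS25] verifies the second hypothesis for $s$ up to about $0.06$, at small mesoscopic scales. The first remains an assumption there, and it is expected to fail at the freezing temperature.

Our purpose is to remove both hypotheses. We show that the spatial variation of $\mu_V$ can take the place of any regularity of the free energy.

### 1.3. Assumptions

- **A1** (Confinement). $V$ is smooth, $V(x)/\log|x|\to+\infty$ at infinity, and $\mu_V$ has a bounded density.
- **A2** (Nondegenerate density). On a connected open set $\Omega\subset\Sigma$, the density $\mu_V$ is smooth and positive, and its critical points are nondegenerate.
- **A3** (Regular edge). We have $s>d-2$ and $\Sigma=\overline\Omega$, and $\partial\Omega$ is smooth. Near $\partial\Omega$, the function $\mu_V/\operatorname{dist}(\cdot,\partial\Omega)^{1-\alpha}$ is smooth and positive up to the boundary. Moreover $\zeta_V>0$ outside $\Sigma$, and $\zeta_V\ge c\operatorname{dist}(\cdot,\Sigma)^{1+\alpha}$ near $\Sigma$.

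Assumption A3 is the smooth version of the one-cut setting of [PS25]. None of the assumptions involves $\beta$.

All three hold for $V=|x|^2$ when $s>d-2$. Indeed, then $\mu_V=c(R^2-|x|^2)_+^{1-\alpha}$, see [BIK15]. Outside $\Sigma$, the radial function $\Delta\zeta_V=2d+(s+2-d)|x|^{-s-2}*\mu_V$ is at least $c\operatorname{dist}(\cdot,\Sigma)^{\alpha-1}$, and two integrations give the bound on $\zeta_V$.

In the Coulomb case, A2 says that $\Delta V$ is a positive Morse function on $\Omega$. This excludes quadratic potentials.

**Notation.** The number $N$ is large. Constants may depend on $d,s,\beta,V$, on the test function, and on the parameter $K$ below. We write $A\preceq B$, or $A=\tilde O(B)$, when $|A|\le(\log N)^CB$.

### 1.4. Main results

#### 1.4.1. Local laws

The first result is an a priori estimate. It loses a power of $\log N$ compared with the fluctuation bound of [PS25]. In exchange, it holds up to the edge and needs no regularity of $\Sigma$.

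**Theorem 1 (Local laws).** *Assume A1 and let $\beta>0$, $K\ge2$. With probability at least $1-N^{-K}$, we have*

$$\min_{i\ne j}|x_i-x_j|\ge cN^{-1/d}(\log N)^{-1/s},\qquad \max_i\zeta_V(x_i)\le CN^{\frac sd-1}\log N,$$

*and, simultaneously for all $\ell\ge N^{-1/d}$ and all $f\in C^2$ supported in a ball of radius $\ell$,*

$$\mathrm{Fluct}(f)\preceq(\ell N^{1/d})^s\,\ell^2\|D^2f\|_\infty .$$

#### 1.4.2. Fluctuations of linear statistics

We treat two classes of test functions.

- **(I)** A1 and A2 hold, and $\varphi=g*\nu$ with $\nu\in C_c^\infty(\Omega)$, $\int\nu=0$. In the Coulomb case this includes every $\varphi\in C_c^\infty(\Omega)$.
- **(II)** A1, A2 and A3 hold, and $\varphi\in C_c^\infty(\mathbb R^d)$ is arbitrary. Here $\nu$ is the signed density on $\Sigma$ constructed in Proposition 2.1. It has zero integral, and $g*\nu-\varphi$ is constant in $\Omega$.

In both cases we suppose $\nu\ne0$ and set

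$$\sigma^2=\frac1\beta\iint g(x-y)\,d\nu(x)\,d\nu(y)>0. \tag{1.7}$$

**Theorem 2 (Fluctuations control).** *For every $\beta>0$, in cases (I) and (II),*

$$\operatorname{Var}\mathrm{Fluct}(\varphi)\preceq N^{s/d}+N^{2(s-\kappa)/d}.$$

*If $s=1$, so that $d=2$ or $3$, then*

$$(\log N)^{-C}N^{1/d}\le\operatorname{Var}\mathrm{Fluct}(\varphi)\le(\log N)^CN^{1/d}.$$

The following is our main result. A bar denotes centering: $\overline Y=Y-\mathbb EY$.

**Theorem 3 (Central Limit Theorem).** *Let $d=2$, $0<s<1$ and $\beta>0$.*

1. *In cases (I) and (II), $N^{-s/2}\operatorname{Var}\mathrm{Fluct}(\varphi)\to\sigma^2$, and*
$$d_{\rm TV}\Big(N^{-s/4}\,\overline{\mathrm{Fluct}(\varphi)},\ \mathcal N(0,\sigma^2)\Big)\preceq N^{-(1-s)/4}.$$

2. *Assume A1 and A2, and let $z\in\Omega$ satisfy $\nabla\mu_V(z)\ne0$. Let $\nu\in C_c^\infty(\mathbb R^2)$ be nonzero with zero integral, and let $\varphi=(g*\nu)((\cdot-z)/\ell)$. There is $\ell_0>0$ such that, for $N^{-1/2}\le\ell\le\ell_0$ and $r=\ell N^{1/2}$,*
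$$d_{\rm TV}\Big(r^{-s/2}\,\overline{\mathrm{Fluct}(\varphi)},\ \mathcal N(0,\sigma^2)\Big)\preceq\ell^{-1/2}r^{-(1-s)/2}.$$
*In particular, the central limit theorem holds for $\ell\ge N^{-\frac{1-s}{2(2-s)}+\epsilon}$, $\epsilon>0$.*

By the Cramér–Wold theorem, case (I) can be restated as follows.

**Corollary 1.1.** *Let $d=2$, $0<s<1$, $\beta>0$, and assume A1 and A2. Then $N^{-s/4}\,\overline{\sum_ig(\cdot-x_i)}$ converges in $\Omega$, modulo constants and in finite-dimensional distributions, to the fractional Gaussian field with covariance $g/\beta$.*

To our knowledge, Theorem 3 is the first central limit theorem with $s>0$ and $d\ge2$ that holds for a prescribed potential at every fixed temperature. We center by the exact mean and do not expand it. We do not obtain a Gaussian limit for $s\ge1$, and that case remains open.

### 1.5. The method

We start from the Ward identity, which is the infinitesimal form of the transport method [Jo98, AHM15, LS18], and combine it with Stein's method as in [LLW19]. Let $L=N^{1/d}$. The problem reduces to showing that a smooth average of the stress tensor, whose natural size is $L^d$, fluctuates by $o(L^{d-s/2})$. This is the term that [Se23, PS25] control through the smoothness of the free energy.

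We argue instead as follows. Condition the gas on any event whose probability is not too small. The resulting law almost minimizes the free energy. Take its restriction to a domain, move it for a time $t$ along a flow that preserves $\mu_V$, and glue it into an independent sample of the gas. To first order, the free energy of the piece changes by $t$ times its mean stress. The elastic remainder is $O(t^2L^d)$, and for $s\le d-1$ the gluing costs $\tilde O(L^{d-1})$.

It follows that the mean stresses of all conditioned laws are approximate supergradients of the same function of one variable. Averaging along the flow determines them up to $\tilde O(L^{d-1/2})$, whether or not that function is differentiable. Where $\nabla\mu_V\neq0$, flows that preserve $\mu_V$ can change volumes, so the argument controls the pressure as well as the shear. Finally, $L^{d-1/2}\ll L^{d-s/2}$ exactly when $s<1$.

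The relation between stress and the displacement of a material domain goes back to Eshelby [Es51]. Averaging over the position and orientation of a cut, to control long-range interactions, is an idea of Graf and Schenker [GS95]. Our proof of Theorem 1 adapts to positive temperature the maximum principle arguments used for energy minimizers in [DS07, PeS17]. Related one-particle arguments for Coulomb gases appear in [Am18, Th24].

### 1.6. Plan of the paper

Section 2 constructs the transport field. Section 3 proves Theorem 1 and deduces estimates on quadratic statistics. Section 4 proves Theorems 2 and 3, assuming that the stress concentrates. Section 5 establishes the gluing inequality, from which Section 6 derives that concentration. No result of [PS25] is used.

## 2. Solving the transport problem

For $\psi\in C_c^\infty(\mathbb R^d,\mathbb R^d)$, define the bounded continuous function

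$$\Xi\psi(x)=\psi(x)\cdot\nabla V(x)+\int\nabla g(x-y)\cdot(\psi(x)-\psi(y))\,d\mu_V(y). \tag{2.1}$$

By regularizing $g$ and passing to the limit, we have in the sense of distributions

$$\Xi\psi=\psi\cdot\nabla\zeta_V-g*\operatorname{div}(\mu_V\psi). \tag{2.2}$$

In case (II) we use the following special case of the boundary regularity theorem of Hörmander and Grubb [Gr15, Theorem 4.4 and Proposition 4.1].

*Let $\Omega$ be smooth and bounded, and let $0<\alpha<1$. Let $T$ be a Fourier multiplier whose symbol is smooth and equals $|\xi|^{-2\alpha}$ for $|\xi|\ge1$. Suppose that $\nu\in H^{-\alpha}(\mathbb R^d)$ is supported in $\overline\Omega$ and that $T\nu|_\Omega\in C^\infty(\overline\Omega)$. Then $\nu$ is a function, smooth in $\Omega$, and near $\partial\Omega$ the product $\operatorname{dist}(\cdot,\partial\Omega)^{\alpha}\nu$ is smooth up to the boundary.*

**Proposition 2.1.** *In case (II), there is a signed density $\nu$ on $\Sigma$, with zero integral, such that $g*\nu-\varphi$ is constant in $\Omega$. In both cases, there are $\psi\in C_c^\infty(\mathbb R^d,\mathbb R^d)$ and $c\in\mathbb R$ such that*

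$$-\operatorname{div}(\mu_V\psi)=\nu,\qquad|\Xi\psi-\varphi-c|\le C\zeta_V,\qquad\int\psi\cdot\nabla\varphi\,d\mu_V=\beta\sigma^2. \tag{2.3}$$

*In case (I), $\psi$ is supported in $\Omega$ and $\Xi\psi=\varphi$.*

*Proof.* Since $\Omega$ is connected, every function of $C_c^\infty(\Omega)$ with zero integral is the divergence of a field in $C_c^\infty(\Omega,\mathbb R^d)$. In case (I), we apply this to $-\nu$, divide the field by $\mu_V$, and use (2.2).

In case (II), consider the distributions of $H^{-\alpha}$ that are supported in $\Sigma$ and have zero mass. Since $2\alpha<d$, the form $\iint g\,d\nu\,d\nu$ is the square of an equivalent Hilbert norm on this space. The minimizer $\nu$ of $\frac12\iint g\,d\nu\,d\nu-\langle\nu,\varphi\rangle$ satisfies $g*\nu=\varphi+c$ in $\Omega$. Convolution with $g$ differs from a multiple of $T$ by convolution with a smooth function, so the quoted theorem applies.

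Use normal coordinates $(y,\tau)$ near $\partial\Omega$, where $\tau$ is the distance to the boundary, and let $J$ be the volume element. Then $J\mu_V=\tau^{1-\alpha}w_1$ and $J\nu=\tau^{-\alpha}w_2$, with $w_1>0$ and $w_2$ smooth. The field

$$\psi_0=-\frac1{w_1(y,\tau)}\Big(\int_0^1t^{-\alpha}w_2(y,t\tau)\,dt\Big)\partial_\tau$$

is smooth up to the boundary and satisfies $-\operatorname{div}(\mu_V\psi_0)=\nu$ near $\partial\Omega$.

Cutting $\psi_0$ off away from $\partial\Omega$ leaves an error in $C_c^\infty(\Omega)$. This error has zero integral, because $\mu_V$ vanishes on $\partial\Omega$, so we can correct it as in case (I). We then extend the field smoothly to $\mathbb R^d$, with compact support.

By (2.2), $\Xi\psi-\varphi-c$ vanishes in $\Omega$. The integral in (2.1) is a commutator applied to $\mu_V\in C^{1-\alpha}(\mathbb R^d)$. Up to a smoothing term, this commutator is a pseudodifferential operator of order $-2\alpha$. It therefore gains $2\alpha$ derivatives in Hölder spaces [St93, Ch. VI, §5.3], and $\Xi\psi\in C^{1+\alpha}_{\rm loc}$. Hence $\Xi\psi-\varphi-c=O(\operatorname{dist}(\cdot,\Sigma)^{1+\alpha})$ near $\Sigma$, and A3 gives the inequality in (2.3).

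In both cases, $\int\psi\cdot\nabla\varphi\,d\mu_V=\int\varphi\,d\nu=\beta\sigma^2$. ∎

## 3. Splitting, local laws and kernel estimates

### 3.1. Blow-up and splitting

We dilate space by $L=N^{1/d}$ and set

$$\mu(x)=\mu_V(x/L),\qquad\zeta(x)=L^{d-s}\zeta_V(x/L),\qquad\Sigma'=L\Sigma.$$

The density $\mu$ is bounded and has mass $N$. For a finite configuration $X$ with any number of points, let $q_X=\sum_{x\in X}\delta_x-\mu$ and $h_X=g*q_X$, and define

$$\mathsf H(X)=\frac12\iint_{x\ne y}g(x-y)\,dq_X\,dq_X+\sum_{x\in X}\zeta(x). \tag{3.1}$$

Then

$$\mathsf H(X\cup\{y\})-\mathsf H(X)=(h_X+\zeta)(y)=\sum_{x\in X}g(y-x)+L^{d-s}\big(V(y/L)-c_V\big). \tag{3.2}$$

Let $Z_n=\frac1{n!}\int_{(\mathbb R^d)^n}e^{-\beta\mathsf H}$, and let $\mathbb P_n$ be the corresponding law on $n$-point configurations, with expectation $\mathbb E_n$. Expanding $\mathcal H_N$ around $N\mu_V$ shows that $\mathbb P_N$ is the dilation of (1.1). For $X=\{x_1,\dots,x_n\}$ we write $h_i=h_{X\setminus\{x_i\}}$.

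**Lemma 3.1 (Maximum principle).** *Let $\nu_1\neq0$ and $\nu_2$ be finite positive measures with compact support, where $\nu_1$ has a bounded density. Suppose that $g*\nu_1\le g*\nu_2+c$ on $\operatorname{supp}\nu_1$.*

1. *If $c\ge0$, the inequality holds in all of $\mathbb R^d$.*
2. *If $\nu_2(\mathbb R^d)\le\nu_1(\mathbb R^d)$, then $c\ge0$.*

*Proof.* The first item is the complete maximum principle for Riesz kernels of order $2\alpha\le2$ [La72, Theorems 1.27 and 1.29].

For the second, let $\omega$ be the capacitary measure of $\operatorname{supp}\nu_1$. By Frostman's theorem [La72, Ch. II], $g*\omega\le1$ everywhere, with equality $\nu_1$-almost everywhere. Integrating the hypothesis against $\omega$ gives $\nu_1(\mathbb R^d)\le\nu_2(\mathbb R^d)+c\,\omega(\mathbb R^d)$. ∎

Taking $\nu_1=\mu$, we find for every finite configuration $Y$ that

$$\inf_{\mathbb R^d}h_Y\ge\min\big(0,\min_{\Sigma'}h_Y\big),\qquad\text{and}\qquad\min_{\Sigma'}h_Y\le0\ \text{ if }\#Y\le N. \tag{3.3}$$

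### 3.2. Proof of Theorem 1

Fix $K\ge2$. We first show that each particle nearly minimizes the potential created by the others.

**Lemma 3.2.** *For every configuration $Y$ with at most $2N$ points,*

$$\int e^{-\beta(h_Y+\zeta)}\ge N^{-C}\exp\big(-\beta\min_{\Sigma'}h_Y\big). \tag{3.4}$$

*For $1\le n\le2N$, with $\mathbb P_n$-probability at least $1-N^{-K}$,*

$$h_i(x_i)+\tfrac12\zeta(x_i)\le\min_{\Sigma'}h_i+C\log N\qquad\text{for all }i. \tag{3.5}$$

*Proof.* Let $y_0$ minimize $h_Y$ on $\Sigma'$. Since $\|g*\mu\|_\infty\le CN$, averaging $h_Y$ against $\mu/N$ gives $h_Y(y_0)\le CN$. Hence $\sum_{y\in Y}g(y_0-y)\le CN$, and $\operatorname{dist}(y_0,Y)\ge cN^{-1/s}$.

By (3.2), the gradient of $h_Y+\zeta$ is at most $N^C$ on $B(y_0,cN^{-1/s}/2)$. Thus $h_Y+\zeta\le h_Y(y_0)+1$ on a ball of radius $N^{-C}$, which proves (3.4).

Given the other particles, $x_i$ has density proportional to $e^{-\beta(h_i+\zeta)}$. By (3.4) and A1,

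$$\mathbb E_n\exp\Big(\beta\big(h_i(x_i)+\tfrac12\zeta(x_i)-\min_{\Sigma'}h_i\big)\Big)\le N^C\int e^{-\beta\zeta/2}\le N^{C'}.$$

Markov's inequality and a union bound give (3.5). ∎

The rest of the argument is deterministic.

**Lemma 3.3.** *Suppose that $X$ has between $N$ and $2N$ points and that*

$$h_i(x_i)\le\inf_{\mathbb R^d}h_i+C\log N\qquad\text{for all }i. \tag{3.6}$$

*Then the points of $X$ are $4\delta$-separated, where $\delta=c(\log N)^{-1/s}$. If $\rho$ denotes the uniform probability density on $B(0,\delta)$, then*

$$\|\rho*h_X\|_\infty\le C\log^2N,\qquad\max_ih_i(x_i)\ge-C\log^2N.$$

*Proof.* **Step 1: separation.** Since $s+2\ge d$, we have for every $x$

$$\int\min\big(|x-y|^{-s},|x-y|^{-s-2}\big)\,d\mu(y)\le C\log N. \tag{3.7}$$

Let $\eta$ be the probability density proportional to $(1+|x|^2)^{-(2d-s)/2}$. The classical identity $g*\eta=\frac1s(1+|x|^2)^{-s/2}$, see [Li83], shows that $k=g-g*\eta$ satisfies

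$$\max(0,g-\tfrac1s)\le k\le C\min(|x|^{-s},|x|^{-s-2}).$$

By (3.6),

$$\sum_{j\ne i}k(x_i-x_j)-k*\mu(x_i)=h_i(x_i)-\eta*h_i(x_i)\le C\log N.$$

With (3.7), this gives $g(x_i-x_j)\le C\log N$ for all $i\ne j$, which is the separation.

**Step 2: the potential near a particle.** Let $|x-x_i|\le\delta$. By separation, the $m$-th closest point of $X\setminus\{x_i\}$ to $x$ is at distance at least $c\delta m^{1/d}$. Therefore

$$\sum_{j\ne i}|x-x_j|^{-s-2}\le C\delta^{-s-2}\log N. \tag{3.8}$$

By Taylor's formula, (3.7) and (3.8), we obtain for $|y|\le\delta$

$$|h_i(x+y)+h_i(x-y)-2h_i(x)|\le C\log^2N. \tag{3.9}$$

Take $x=x_i$ and bound $h_i(x_i-y)$ from below by (3.6). This shows that $h_i\le h_i(x_i)+C\log^2N$ on $\overline B(x_i,\delta)$. Averaging (3.9) over $y$ gives the same bound for $\rho*h_i$. Finally, $\rho*g\le C\delta^{-s}$. With $b=\max_ih_i(x_i)$, we get

$$\rho*h_X\le b+C\log^2N\qquad\text{on }\bigcup_i\overline B(x_i,\delta). \tag{3.10}$$

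**Step 3: conclusion.** Apply Lemma 3.1 with $\nu_1=\sum_i\rho(\cdot-x_i)$ and $\nu_2=\rho*\mu$. It shows that $b\ge-C\log^2N$ and that (3.10) holds everywhere. Each $h_i$ tends to zero at infinity, so (3.6) gives $b\le C\log N$. This bounds $\rho*h_X$ from above.

For an index $i$ achieving $b$, (3.6) gives $h_X\ge h_i\ge b-C\log N$ everywhere. This is the lower bound. ∎

*Proof of Theorem 1.* Let $\mathcal G$ be the event (3.5) for $n=N$. By (3.3), $\min_{\Sigma'}h_i=\inf h_i$. On $\mathcal G$ we therefore have (3.6), as well as $\zeta(x_i)\le C\log N$. Lemma 3.3 gives the separation.

Let $f\in C^2$ be supported in a ball of radius $\ell\ge1$. Up to a constant factor, $\int\rho*f\,dq_X$ equals $\int(\rho*h_X)\,(-\Delta)^\alpha f$. By scaling,

$$\|(-\Delta)^\alpha f\|_{L^1}\le C\ell^{s+2}\|D^2f\|_\infty.$$

Moreover, separation gives $\int(f-\rho*f)\,dq_X\preceq\ell^d\|D^2f\|_\infty$. Since $d\le s+2$,

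$$\int f\,dq_X\preceq\ell^{s+2}\|D^2f\|_\infty\qquad\text{for all }X\in\mathcal G. \tag{3.11}$$

Undoing the dilation proves the theorem. ∎

By A1, configurations in $\mathcal G$ lie in a ball $B(0,CL)$. We set $P_0=\mathbb P_N(\cdot\mid\mathcal G)$.

**Lemma 3.4.** *The intensity of $P_0$ has a density bounded by $\tilde O(1)$. Moreover, for $0\le n\le2N$,*

$$Z_n\le Z_N\exp\big(C|n-N|\log^2N\big). \tag{3.12}$$

*Proof.* The first claim follows by isotropic averaging, as in [Th24]. Suppose that $Y\cup\{x\}\in\mathcal G$. By (3.2) and (3.8), the Hessian of $U=h_Y+\zeta$ is $\tilde O(1)$ on $B(x,\delta)$. So there is a deterministic $\delta'\le\delta$, with $1/\delta'\preceq1$, such that the average of $U$ on $B(x,\delta')$ is at most $U(x)+1$. By Jensen's inequality,

$$e^{-\beta U(x)}\le \frac{e^\beta}{|B(x,\delta')|}\int_{B(x,\delta')}e^{-\beta U}.$$

Integrating over $Y$ bounds the intensity of $P_0$ at $x$ by $\tilde O(1)\,\mathbb E_N\#(X\cap B(x,\delta'))$. By separation, this expectation is at most $1+N^{1-K}$.

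For $n<N$, (3.2), (3.3) and (3.4) give

$$(n+1)\frac{Z_{n+1}}{Z_n}=\mathbb E_n\int e^{-\beta(h_X+\zeta)}\ge N^{-C}.$$

For $N<n\le2N$, (3.2) gives

$$\frac{Z_{n-1}}{Z_n}\int e^{-\beta\zeta}=\mathbb E_n\sum_ie^{\beta h_i(x_i)}.$$

On the event (3.5), we claim that $\max_ih_i(x_i)\ge-C\log^2N$. This is clear if some $h_i(x_i)$ is nonnegative. Otherwise (3.3) and (3.5) imply (3.6), and Lemma 3.3 applies. Since $\int e^{-\beta\zeta}\le CN$, we get $Z_{n-1}/Z_n\ge e^{-C\log^2N}$. Multiplying these ratios proves (3.12). ∎

### 3.3. Kernel estimates and the stress

Let $B\subset B(0,CL)$ be a ball whose radius is comparable to $r\ge1$. A smooth function $f$ is *adapted* to $B$ if it is supported in $B$ and $|D^jf|\le C_jr^{-j}$ for all $j$. All estimates below are uniform once the $C_j$ are fixed.

Let $\theta\in\{0,1\}$. A kernel $W(x,y)$, smooth off the diagonal, is *of type $\theta$* if it vanishes for $x\notin B$ and, for $i,j\le2$,

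$$|D_x^iD_y^jW|\le C\min\Big(1,\frac{|x-y|}r\Big)^\theta\min(|x-y|,r)^{-i}\,|x-y|^{-s-j}. \tag{3.13}$$

The next lemma plays the role of the commutator estimates in [PS25].

**Lemma 3.5.** *Let $W$ be of type $\theta$.*

1. *For $X\in\mathcal G$, we have $\iint_{x\ne y}W\,dq_X\,dq_X\preceq r^{d-2\kappa\theta}$.*
2. *Let $X,X'$ be independent random elements of $\mathcal G$, one of which has law $P_0$. Let $\Phi$ be a diffeomorphism with $|D\Phi|+|D\Phi^{-1}|+r|D^2\Phi|\le C$. Then*
$$\mathbb E\iint W(x,y)\,d(\Phi_\#q_X)(x)\,dq_{X'}(y)\preceq r^{d-2\kappa\theta}.$$

*Proof.* By the chain rule, $\Phi_\#q_X$ satisfies (3.11) for $1\le\ell\le Cr$. We split $W$ smoothly into a part where $|x-y|\le2$ and $O(\log N)$ dyadic parts where $|x-y|\sim\ell\ge1$.

In the first part, $|W|\le Cr^{-\theta}|x-y|^{-s}$, and the contribution is $\tilde O(r^{d-\theta})$. In item 1, this follows from separation and the boundedness of $\mu$. In item 2, we first average over the configuration with law $P_0$, using Lemma 3.4, and then use the separation of the other one.

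For $\ell\le r$, a partition of unity in $x$ splits the dyadic part into $C(r/\ell)^d$ pieces $W'$. Each is supported in a product of balls of radius $C\ell$ and satisfies $|D_x^2D_y^2W'|\le C(\ell/r)^\theta\ell^{-s-4}$. We apply (3.11) to $D_x^2W'$ in the variable $y$, and then apply it in $x$. The total contribution is

$$\preceq(r/\ell)^{d-\theta}\ell^s\le\max(r^{d-\theta},r^s)=r^{d-2\kappa\theta}.$$

For $\ell>r$, we apply (3.11) at scale $\ell$ in $y$ and at scale $r$ in $x$. The contribution is $\tilde O(r^s)$. ∎

For a matrix field $a$ and a vector field $v$, define the *stress*

$$\mathsf S[a]=\frac\beta2\iint_{x\ne y}\nabla g(x-y)\cdot a(x)(x-y)\,dq_X\,dq_X-\sum_{x\in X}\operatorname{tr}a(x) \tag{3.14}$$

and the *anisotropy*

$$\mathsf A[v]=\frac\beta2\iint_{x\ne y}\nabla g(x-y)\cdot(v(x)-v(y))\,dq_X\,dq_X-\sum_{x\in X}\operatorname{div}v(x). \tag{3.15}$$

**Lemma 3.6.** *If $a$ and $v/r$ are adapted to $B$, then on $\mathcal G$*

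$$\mathsf S[a]\preceq r^d,\qquad\mathsf A[v]=\mathsf S[Dv]+\tilde O(r^{d-2\kappa}).$$

*Proof.* The kernel in (3.14) is of type 0, and $B$ contains $\tilde O(r^d)$ points. This proves the first bound.

Let $\vartheta$ be adapted to $3B$ and equal to $1$ on $2B$. The kernel of $\mathsf A[v]-\mathsf S[Dv]$ is $\beta/2$ times

$$\vartheta(x)\nabla g(x-y)\cdot\big(v(x)-v(y)-Dv(x)(x-y)\big)-(1-\vartheta(x))\nabla g(x-y)\cdot v(y).$$

The first term is of type 1 by Taylor's formula. The second is of type 1 after exchanging $x$ and $y$. ∎

## 4. Proof of Theorems 2 and 3

Let $0<\gamma\le1$ and $r\ge1$. We say that $B=B(z,r)$ is *$\gamma$-regular* if $B^*=B(z,6dr)$ is contained in $L\Omega$ and, on $B^*$,

$$|\nabla\log\mu|\ge c\gamma r^{-1},\qquad|D^j\log\mu|\le C_j\gamma r^{-j}\quad(j\ge1). \tag{4.1}$$

The following two propositions are proved in Section 6.

**Proposition 4.1 (Local concentration of the stress).** *Let $a$ be a matrix field adapted to a $\gamma$-regular ball of radius $r$. On $\mathcal G$, outside an event of probability at most $2N^{-K}$,*

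$$\mathsf S[a]=\mathbb E_{P_0}\mathsf S[a]+\tilde O\big(\gamma^{-1/2}r^{d-\kappa}\big).$$

**Proposition 4.2 (Global concentration of the stress).** *Assume A1 and A2, and let $a$ be a fixed smooth matrix field with compact support. Suppose that $a$ is supported in $\Omega$, or that A3 holds. There is a deterministic $m_N$ such that, with probability at least $1-CN^{1-K}$,*

$$\mathsf S[a(\cdot/L)]=m_N+\tilde O(L^{d-\kappa}).$$

**Step 1: the Ward identity.** In the rest of this section, the $x_i$ denote the original, undilated positions. Given $\varphi$, a field $\psi\in C_c^\infty$ and $r\in[1,L]$, set $\psi_L=L\psi(\cdot/L)$ and

$$Y=r^{-s/2}\,\mathrm{Fluct}(\varphi),\qquad\Gamma=\frac{L^{s-d}}{\beta r^s}\sum_i\psi\cdot\nabla\varphi(x_i),$$

$$\mathcal R=r^{-s/2}\Big(\frac{L^{s-d}}\beta\mathsf A[\psi_L]+\mathrm{Fluct}(\Xi\psi-\varphi)\Big).$$

Expanding $\sum_i\delta_{x_i}$ around $N\mu_V$ shows that

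$$\mathcal W:=\frac{L^{s-d}}{\beta r^{s/2}}\sum_i\Big(\beta L^{-s}\psi(x_i)\cdot\nabla_{x_i}\mathcal H_N-\operatorname{div}\psi(x_i)\Big)$$

differs from $Y+\mathcal R$ by a constant. The density (1.1) is smooth, since it vanishes to infinite order on the diagonals. Integration by parts gives $\mathbb E\mathcal W=0$ and, for $f\in C^1(\mathbb R)$,

$$\mathbb E\big[(\overline Y+\overline{\mathcal R})f(\overline Y)\big]=\mathbb E\big[\Gamma f'(\overline Y)\big]. \tag{4.2}$$

The choice $f(y)=y$ yields

$$\big|\,\|\overline Y\|_2^2-\mathbb E\Gamma\,\big|\le\|\overline{\mathcal R}\|_2\,\|\overline Y\|_2. \tag{4.3}$$

For every continuous $F$ with values in $[0,1]$, Stein's equation

$$\sigma^2f'(y)-yf(y)=F(y)-\mathbb EF(\mathcal N(0,\sigma^2))$$

has a $C^1$ solution with $\|f\|_\infty+\|f'\|_\infty\le C(\sigma)$, see [CGS11, Lemma 2.4]. Thus (4.2) also gives

$$d_{\rm TV}\big(\overline Y,\mathcal N(0,\sigma^2)\big)\le C\big(\|\overline{\mathcal R}\|_2+\mathbb E|\Gamma-\sigma^2|\big). \tag{4.4}$$

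We need a crude bound to discard exceptional events. We have $|\mathcal W|\le N^C(1+|\mathcal H_N|)$ and

$$\mathbb E\exp\big(\tfrac\beta2L^{-s}\mathcal H_N\big)=\frac{Z_{N,\beta/2}}{Z_{N,\beta}}\le e^{N^C}.$$

Here the numerator is bounded using $g\ge0$, and the denominator by Jensen's inequality with respect to $\mu_V^{\otimes N}$. Hence $\mathcal R$ and $\Gamma$ have $L^4$ norms at most $N^C$, with $C$ independent of $K$. Choosing $K$ large, we may neglect events of probability $CN^{1-K}$ in (4.3) and (4.4).

**Step 2: the macroscopic case.** Take $r=L$, and take $\psi$ from Proposition 2.1. By (2.3) and Theorem 1, $\Gamma=\sigma^2+\tilde O(L^{s-d})$ on $\mathcal G$. By Lemma 3.6 and Proposition 4.2, $\mathsf A[\psi_L]$ is within $\tilde O(L^{d-\kappa})$ of a constant, outside a negligible event.

In case (I), $\mathrm{Fluct}(\Xi\psi-\varphi)=0$. In case (II), it is bounded by $C\sum_i\zeta_V(x_i)$. On $\mathcal G$ we have $\zeta_V(x_i)\preceq L^{-2\alpha}$, so A3 gives

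$$\operatorname{dist}(x_i,\Sigma)\preceq L^{-2\alpha/(1+\alpha)}\le L^{-\kappa}. \tag{4.5}$$

By separation, there are $\tilde O(L^{d-\kappa})$ particles outside $\Sigma$. Hence $\mathrm{Fluct}(\Xi\psi-\varphi)\preceq L^{s-\kappa}$ on $\mathcal G$. In both cases, we obtain

$$\|\overline{\mathcal R}\|_2\preceq L^{s/2-\kappa},\qquad\mathbb E|\Gamma-\sigma^2|\preceq L^{s-d}. \tag{4.6}$$

By (4.3), $\|\overline Y\|_2\le C+\|\overline{\mathcal R}\|_2$, which is the upper bound of Theorem 2. If $s=1$, then $\kappa=\frac12$, and (4.3) gives

$$\tfrac12\sigma^2\le\|\overline Y\|_2\big(\|\overline Y\|_2+\|\overline{\mathcal R}\|_2\big)\preceq\|\overline Y\|_2.$$

This is the lower bound.

If $d=2$ and $s<1$, then $L^{s/2-\kappa}=N^{-(1-s)/4}$. The first part of Theorem 3 follows from (4.3), (4.4) and (4.6).

**Step 3: the mesoscopic case.** Write $\nu=-\operatorname{div}\xi$ with $\xi\in C_c^\infty$. Take $r=\ell L$ and

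$$\psi(x)=\ell^{s-d+1}\,\frac{\xi((x-z)/\ell)}{\mu_V(x)}.$$

For small $\ell_0$, this field is supported in $\Omega$, and $\Xi\psi=\varphi$ by (2.2). Set $v=\ell^{d-s}\psi_L$, so that $\mathcal R=\beta^{-1}r^{s/2-d}\mathsf A[v]$.

The field $v/r$ is adapted to $B(Lz,Cr)$, and this ball is $\ell$-regular because $\nabla\mu_V(z)\ne0$. Lemma 3.6 and Proposition 4.1 give $\|\overline{\mathcal R}\|_2\preceq\ell^{-1/2}r^{(s-1)/2}$. By Theorem 1, on $\mathcal G$,

$$\Gamma=\frac1\beta\int\xi\cdot\nabla(g*\nu)+\tilde O(r^{s-d})=\sigma^2+\tilde O(r^{s-d}).$$

The second part of Theorem 3 follows from (4.4). ∎

## 5. Local free energies and gluing

We return to dilated coordinates. Fix a ball $B=B(z,r)$ with $r\ge1$ and $B^*=B(z,6dr)\subset L\Omega$.

### 5.1. Random domains

A fixed cut may create a surface charge whose energy is much larger than the area of the cut. Averaging over the cut removes this effect.

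We use the coordinates $(x-z)/r$. A *random half-space* is a set $\{x\cdot e>b\}$, where $(e,b)$ has a smooth, compactly supported density on $\mathbb S^{d-1}\times\mathbb R$.

Fix $2d$ independent random half-spaces, close enough to $\{\pm x_j>-2\}$ that their intersection $Q$ always satisfies $B(0,1)\subset Q\subset B(0,3d)$. A *random domain* is a set $A=Q\cap H$, where $H$ is another independent random half-space. Constants may depend on the support and the derivatives of the density of $H$.

We write $\mathbf P$ and $\mathbf E$ for probability and expectation over $A$, and we set

$$\chi(x)=\mathbf P(x\in A),\qquad\mathsf c(x,y)=\mathbf P(x\in A,\ y\notin A).$$

**Lemma 5.1.**

1. *The function $\chi$ is adapted to $B(z,3dr)$, and for $i,j\le2$*
$$|D_x^iD_y^j\mathsf c|\le C\min\Big(1,\frac{|x-y|}r\Big)\min(|x-y|,r)^{-i}\,|x-y|^{-j}. \tag{5.1}$$
2. *Every function adapted to $B$ can be written as $c_1\chi_1-c_2\chi_2$, where $\chi_1,\chi_2$ come from random domains. The numbers $c_1,c_2$ and the constants of these domains are bounded uniformly.*

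*Proof.* By scaling, we may take $z=0$ and $r=1$. For a random half-space $H$ with density $p$, let $G(e,\tau)=\int_{-\infty}^\tau p(e,b)\,db$. With $\omega=(x-y)/|x-y|$,

$$\mathbf P(x,y\in H)=\int_{e\cdot\omega<0}G(e,x\cdot e)\,de+\int_{e\cdot\omega>0}G(e,y\cdot e)\,de.$$

The right side is a smooth function of the three independent variables $(x,y,\omega)$, as one sees by rotating the hemispheres to fixed ones. When $x=y$, it equals $\mathbf P(x\in H)$ for every $\omega$.

By independence, $\mathbf P(x,y\in A)$ has the same two properties. Thus $\mathsf c$ is a smooth function of $(x,y,\omega)$ that vanishes for $x=y$. On bounded sets, its derivatives of order $k$ in $(x,y)$ are therefore $O(|x-y|^{1-k})$. Since $\mathsf c=0$ for $|x|>3d$, and $\mathsf c=\chi(x)$ for $|y|>3d$, this proves (5.1).

Now let $f$ be adapted to $B$. Fourier inversion in polar coordinates gives

$$f(x)=\int_{\mathbb S^{d-1}}G_f(e,x\cdot e)\,de,\qquad G_f(e,\tau)=(2\pi)^{-d}\operatorname{Re}\int_0^\infty\hat f(te)\,e^{it\tau}t^{d-1}\,dt.$$

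The function $G_f$ is smooth, with bounded derivatives. Multiply it by a cutoff in $\tau$ equal to $1$ on $[-3d,3d]$, and let $p$ be the $\tau$-derivative of the product. Then

$$f(x)=\iint\mathbf 1_{\{x\cdot e>b\}}\,p(e,b)\,db\,de\qquad\text{for }|x|\le3d.$$

Write $p=(p+p_0)-p_0$, where $p_0\ge2|p|$ is a smooth bump of mass at least $1$, and normalize both terms to be probability densities. It remains to multiply the last identity by $\mathbf P(x\in Q)$. This function equals $1$ on $B$ and vanishes for $|x|>3d$. ∎

### 5.2. Transport of a domain

Let $0<\lambda\le1$, and let $v$ be a smooth vector field on $B^*$ such that

$$\operatorname{div}(\mu v)=0,\qquad|v|\le Cr,\qquad|D^jv|\le C_j\lambda r^{1-j}\quad(j\ge1). \tag{5.2}$$

Let $\vartheta$ be adapted to $B^*$ and equal to $1$ on $B(z,5dr)$, and let $\Phi_t$ be the flow of $\vartheta v$. Choose a constant $u_0\in(0,1)$ such that $|\Phi_t(x)-x|\le r$ and $|D\Phi_t-I|\le\frac12$ for $|t|\le2u_0$.

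For such $t$, the restriction of $\Phi_t$ to $B(z,4dr)$ preserves $\mu$. On that ball, the equation $\partial_tD\Phi_t=Dv(\Phi_t)D\Phi_t$ and (5.2) give

$$|D^j(D\Phi_t-I-tDv)|\le C_j\lambda t^2r^{-j}\qquad(j\ge0). \tag{5.3}$$

For a random domain $A$ and $|u|\le u_0$, set $A_u=\Phi_u(A)\subset B(z,4dr)$. Define $\chi_u$ and $\mathsf c_u$ from $A_u$ as above. They are the compositions of $\chi$ and $\mathsf c$ with $\Phi_{-u}$. In particular $\mathsf c_u$ satisfies (5.1), so that $g(x-y)\,\mathsf c_u(x,y)$ is of type 1.

Transporting the part of $X$ that lies in $A_u$ will change its free energy by the expectation of

$$\Delta_{u,t}(X)=\frac\beta2\iint_{\substack{x,y\in A_u\\x\ne y}}\big(g(\Phi_tx-\Phi_ty)-g(x-y)\big)\,dq_X\,dq_X-\sum_{x\in X\cap A_u}\log\det D\Phi_t(x).$$

**Lemma 5.2.** *For $X\in\mathcal G$ and $|u|,|u+t|\le u_0$,*

$$\mathbf E\,\Delta_{u,t}(X)=t\,\mathsf S[\chi_uDv]+\tilde O\big(\lambda t^2r^d+r^{d-2\kappa}\big),\qquad\mathbf E\,|q_X(A_u)|\preceq r^{d-2\kappa}.$$

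*Proof.* Averaging over $A$ replaces $\mathbf 1_{A_u}(x)\mathbf 1_{A_u}(y)$ by $\chi_u(x)-\mathsf c_u(x,y)$. For $x,y\in B(z,4dr)$, write

$$\Phi_tx-\Phi_ty=(I+M)(x-y),\qquad M=\int_0^1(D\Phi_t-I)\big(y+\tau(x-y)\big)\,d\tau.$$

By (5.3), $M=tDv(x)+M_1+M_2$, where $M_1$ vanishes on the diagonal and

$$|D^jM|\le C_j\lambda|t|r^{-j},\qquad|D^jM_1|\le C_jr^{-j},\qquad|D^jM_2|\le C_j\lambda t^2r^{-j}.$$

For $w\ne0$ and $|M|\le\frac12$, the function $g(w+Mw)-g(w)-\nabla g(w)\cdot Mw$ is smooth. It is homogeneous of degree $-s$ in $w$ and vanishes to second order at $M=0$. Consequently,

$$(\chi_u(x)-\mathsf c_u)\big(g(\Phi_tx-\Phi_ty)-g(x-y)\big)=t\chi_u(x)\nabla g(x-y)\cdot Dv(x)(x-y)+\lambda t^2W_0+W_1.$$

Here $W_0$ collects the term in $M_2$ and the Taylor remainder, and is of type 0. The kernel $W_1$ collects the remaining terms, each of which contains $M_1$ or $\mathsf c_u$, and is of type 1.

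We also have $\log\det D\Phi_t=t\operatorname{div}v+O(\lambda t^2)$ on $B(z,4dr)$. The first claim now follows from Lemma 3.5.

For the second claim, note that $\mathsf c_u(x,x)=0$, so that

$$\mathbf E\,q_X(A_u)^2=\int\chi_u\,dq_X\int\vartheta\,dq_X-\iint_{x\ne y}\mathsf c_u(x,y)\vartheta(y)\,dq_X\,dq_X.$$

The first term is $\tilde O(r^{2s})$ by (3.11). The kernel $r^{-s}\mathsf c_u(x,y)\vartheta(y)$ is of type 1, so the second term is $\tilde O(r^{s+d-2\kappa})$. Since $s\le d-2\kappa$, the Cauchy–Schwarz inequality concludes the proof. ∎

### 5.3. The gluing inequality

Let $\pi=\sum_{n\ge0}dx_1\cdots dx_n/n!$ be the reference measure on finite configurations. For a law $P$ with density $p$, set $\operatorname{Ent}(P)=\int p\log p\,d\pi$. Denote by $P_A$ the law of $X\cap A$. Since $\pi$ factorizes over disjoint sets,

$$\operatorname{Ent}(P_A)+\operatorname{Ent}(P_{A^c})\le\operatorname{Ent}(P), \tag{5.4}$$

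with equality when the two parts are independent.

Let $\mathsf H_A$ be defined as in (3.1), with both integrals and the sum restricted to $A$. The *local free energy* is

$$\mathsf F(P,A)=\beta\,\mathbb E_P\mathsf H_A+\operatorname{Ent}(P_A).$$

We call a law *admissible* if it is of the form $P=\mathbb P_N(\cdot\mid\mathcal B)$, with $\mathcal B\subset\mathcal G$ and $\mathbb P_N(\mathcal B)\ge N^{-K}$. In particular, $P_0$ is admissible. An admissible law has a bounded density and is carried by configurations in a bounded set, so its local entropies are bounded functions of $A$. It satisfies

$$\beta\,\mathbb E_P\mathsf H+\operatorname{Ent}(P)=-\log Z_N-\log\mathbb P_N(\mathcal B)\le-\log Z_N+K\log N. \tag{5.5}$$

In the other direction, let $R$ be any law on configurations $Y$ with at most $2N$ points. The Gibbs variational principle and (3.12) give

$$\beta\,\mathbb E_R\mathsf H+\operatorname{Ent}(R)+C\log^2N\ \mathbb E_R|\#Y-N|\ge-\log Z_N-\log(2N+1). \tag{5.6}$$

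For admissible $P$, define

$$f_P(u)=\mathbf E\,\mathsf F(P,A_u),\qquad S_P(u)=\mathbb E_P\,\mathsf S[\chi_uDv].$$

**Proposition 5.3 (Gluing).** *Let $P$ and $P'$ be admissible, with at least one of them equal to $P_0$. For $|u|,|u+t|\le u_0$,*

$$f_{P'}(u+t)\le f_P(u)+tS_P(u)+\tilde O\big(\lambda t^2r^d+r^{d-2\kappa}\big).$$

*Proof.* **Step 1: the glued configuration.** Fix a realization of $A$, and write $A'=A_{u+t}=\Phi_t(A_u)$. Let $X\sim P$ and $X'\sim P'$ be independent, and let $R$ be the law of

$$Y=\Phi_t(X\cap A_u)\cup(X'\setminus A').$$

Since $\Phi_t$ sends $\mathbf 1_{A_u}\mu$ to $\mathbf 1_{A'}\mu$,

$$q_Y=\mathbf 1_{A'}(\Phi_t)_\#q_X+\mathbf 1_{A'^c}\,q_{X'},\qquad\#Y-N=q_X(A_u)-q_{X'}(A').$$

Set $I(q,q')=\iint\mathbf 1_{A'}(x)\mathbf 1_{A'^c}(y)\,g(x-y)\,dq(x)\,dq'(y)$. The function $\zeta$ vanishes on $B^*$, and the two parts of $Y$ are independent. Together with the change of variables formula for the entropy, this gives the exact identity

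$$\beta\,\mathbb E_R\mathsf H+\operatorname{Ent}(R)=\mathsf F(P,A_u)+\mathbb E\,\Delta_{u,t}(X)+\mathsf F(P',A'^c)+\beta\,\mathbb E\,I\big((\Phi_t)_\#q_X,q_{X'}\big). \tag{5.7}$$

**Step 2: comparison with $P'$.** By (5.4) and (5.5),

$$\mathsf F(P',A')+\mathsf F(P',A'^c)+\beta\,\mathbb E\,I(q_{X'},q_{X'})\le-\log Z_N+K\log N. \tag{5.8}$$

When we combine (5.6), (5.7) and (5.8), both $\log Z_N$ and $\mathsf F(P',A'^c)$ cancel. What remains is

$$\begin{aligned}\mathsf F(P',A')\le{}&\mathsf F(P,A_u)+\mathbb E\,\Delta_{u,t}(X)+\beta\,\mathbb E\,I\big((\Phi_t)_\#q_X,q_{X'}\big)-\beta\,\mathbb E\,I(q_{X'},q_{X'})\\&+C\log^2N\,\big(1+\mathbb E|q_X(A_u)|+\mathbb E|q_{X'}(A')|\big).\end{aligned}$$

**Step 3: averaging over the domain.** After applying $\mathbf E$, both terms involving $I$ have kernel $g\,\mathsf c_{u+t}$, which is of type 1. They are $\tilde O(r^{d-2\kappa})$ by the two items of Lemma 3.5. The other terms are estimated by Lemma 5.2. ∎

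## 6. Concentration of the stress

### 6.1. Stress along a measure-preserving flow

**Lemma 6.1.** *Let $v$ satisfy (5.2), and let $\chi$ be any function adapted to $B$. For every admissible $P$,*

$$\mathbb E_P\mathsf S[\chi Dv]-\mathbb E_{P_0}\mathsf S[\chi Dv]\preceq\lambda^{1/2}r^{d-\kappa}.$$

*Proof.* By Lemma 3.6, the left side is $\tilde O(\lambda r^d)$. We may therefore assume that $\lambda\ge r^{-2\kappa}$.

**Step 1: a common supergradient inequality.** Fix a random domain, and let $f=f_{P_0}$. Proposition 5.3, applied to the pair $(P_0,P)$ with $t=0$, gives $f_P\le f+\tilde O(r^{d-2\kappa})$. Applying it next to the pair $(P,P_0)$, we get for every admissible $P$

$$f(u+t)-f(u)\le tS_P(u)+\tilde O\big(\lambda t^2r^d+r^{d-2\kappa}\big). \tag{6.1}$$

The function $f$ does not depend on $P$. Since $S_P\preceq\lambda r^d$, (6.1) also shows that the oscillation of $f$ on $[-u_0,u_0]$ is $\tilde O(\lambda r^d)$.

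**Step 2: averaging along the flow.** Let $w\ge0$ be a fixed $C^2$ function supported in $(-u_0/2,u_0/2)$, and let $|t|\le u_0/2$. By Taylor's formula and the bound on the oscillation,

$$\begin{aligned}\int w(u)\big(f(u+t)-f(u)\big)\,du&=\int\big(w(u-t)-w(u)\big)\big(f(u)-f(0)\big)\,du\\&=-t\int w'f+\tilde O(\lambda t^2r^d).\end{aligned}$$

Integrate (6.1) against $w$, with the two choices $t=\pm\frac{u_0}2\lambda^{-1/2}r^{-\kappa}$. This gives

$$\int wS_P=-\int w'f+\tilde O\big(\lambda^{1/2}r^{d-\kappa}\big).$$

For a smooth function $\chi$, set

$$D(u;\chi)=(\mathbb E_P-\mathbb E_{P_0})\,\mathsf S\big[(\chi\circ\Phi_{-u})Dv\big].$$

Subtracting the estimates for $P$ and $P_0$, we obtain

$$\int w(u)D(u;\chi)\,du\preceq\lambda^{1/2}r^{d-\kappa} \tag{6.2}$$

whenever $\chi$ comes from a random domain. By linearity and Lemma 5.1, (6.2) holds for every $\chi$ adapted to $B$. By linearity again, it holds for signed $w\in C_c^2((-u_0/2,u_0/2))$.

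**Step 3: removing the average.** Let $w_1$ be the product of $u_+^3/6$ with a smooth cutoff that is supported in $(-u_0/2,u_0/2)$ and equal to $1$ near $0$. Then $w_1\in C_c^2$, and $\delta_0=w_0+w_1^{(4)}$ with $w_0\in C_c^\infty((-u_0/2,u_0/2))$.

Since $\partial_uD(u;\chi)=-D(u;v\cdot\nabla\chi)$, we have

$$D(0;\chi)=\int w_0(u)D(u;\chi)\,du+\int w_1(u)D\big(u;(v\cdot\nabla)^4\chi\big)\,du.$$

By (5.2), $(v\cdot\nabla)^4\chi$ is adapted to $B$. Both integrals are therefore controlled by (6.2). ∎

### 6.2. Proof of Proposition 4.1

Let $m=\log(\mu/\mu(z))$, which is bounded on $B^*$ by (4.1). For $1\le k\le d$, and for $M$ in a fixed basis of the traceless matrices, set

$$v_k=re^{-m}e_k,\qquad v_M=e^{-m}M(x-z).$$

These fields satisfy (5.2), with $\lambda=\gamma$ for $v_k$ and $\lambda=1$ for $v_M$. Their differentials are

$$Dv_k=-re^{-m}\,e_k\otimes\nabla m,\qquad Dv_M=e^{-m}\big(M-M(x-z)\otimes\nabla m\big).$$

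Hence

$$M=e^m\Big(Dv_M-\sum_k\frac{(M(x-z))_k}r\,Dv_k\Big), \tag{6.3}$$

$$\Pi:=\frac{\nabla m\otimes\nabla m}{|\nabla m|^2}=-\sum_k\frac{e^m\,\partial_km}{r|\nabla m|^2}\,Dv_k. \tag{6.4}$$

The matrix $\Pi$ has trace $1$. We can thus write $a=(\operatorname{tr}a)\Pi+a_0$, with $a_0$ traceless and adapted to $B$. By (4.1), (6.3) and (6.4),

$$a=\sum_M\chi_M\,Dv_M+\gamma^{-1}\sum_k\chi_k\,Dv_k,$$

where all the functions $\chi_M$ and $\chi_k$ are adapted to $B$. Lemma 6.1 then gives, for every admissible $P$,

$$\big|\mathbb E_P\mathsf S[a]-\mathbb E_{P_0}\mathsf S[a]\big|\le\tau:=(\log N)^C\gamma^{-1/2}r^{d-\kappa}. \tag{6.5}$$

Suppose that one of the two events $\mathcal G\cap\{\pm(\mathsf S[a]-\mathbb E_{P_0}\mathsf S[a])>\tau\}$ had probability at least $N^{-K}$. Conditioning on it would give an admissible law that violates (6.5). ∎

### 6.3. Proof of Proposition 4.2

We work in the original coordinates. Let $\mathcal C$ be the set of critical points of $\mu_V$ in $\Omega$, and let $\mathcal Z=\mathcal C\cup\partial\Omega$. Take a Whitney partition of unity $(\chi_B)$ of $\mathbb R^d$, associated with boundedly overlapping balls $B=B(x_B,\eta_B)$, where

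$$\eta_B=\frac1{100d}\max\big(\operatorname{dist}(x_B,\mathcal Z),L^{-\kappa}\big),\qquad|D^j\chi_B|\le C_j\eta_B^{-j}.$$

At most $CN$ of these balls meet $\operatorname{supp}a$, and we consider only those. By linearity,

$$\mathsf S[a(\cdot/L)]=\sum_B\mathsf S[(\chi_Ba)(\cdot/L)].$$

**Step 1: interior balls.** Suppose that $x_B\in\Omega$ and $\operatorname{dist}(x_B,\mathcal Z)\ge L^{-\kappa}$. We claim that the dilation of $B$ is $\gamma_B$-regular, with uniform constants, for

$$\gamma_B=\min\big(1,\operatorname{dist}(x_B,\mathcal C)\big)^2.$$

There are three situations.

- At a small distance $\eta$ from a critical point, A2 shows that $|\nabla\log\mu_V|$ is comparable to $\eta$. The higher derivatives are bounded. This is (4.1) with $\gamma=\eta^2$.
- At a small distance $\eta$ from $\partial\Omega$, which occurs only under A3, $\log\mu_V$ is the sum of $(1-\alpha)\log\operatorname{dist}(\cdot,\partial\Omega)$ and a smooth function. This gives (4.1) with $\gamma=1$, and shows that no critical point lies near $\partial\Omega$.
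- Elsewhere, (4.1) holds with $\gamma=1$ by compactness.

In particular, only finitely many critical points are relevant. We apply Proposition 4.1 to each interior ball. On $\mathcal G$, outside an event of probability $CN^{1-K}$, the sum of their contributions differs from a constant by

$$\tilde O\Big(L^{d-\kappa}\sum_B\gamma_B^{-1/2}\eta_B^{d-\kappa}\Big).$$

For each dyadic radius $\eta$, there are $O(\eta^{1-d})$ such balls near $\partial\Omega$, and $O(1)$ near $\mathcal C$. The sum is thus at most

$$C\sum_{\eta\le C\text{ dyadic}}\big(\eta^{1-\kappa}+\eta^{d-1-\kappa}\big),$$

which is finite because $d\ge2$ and $\kappa\le\frac12$.

**Step 2: the remaining balls.** Let $X\in\mathcal G$. A ball contributes only if it meets $\Sigma$ or contains a particle.

If $a$ is supported in $\Omega$, the remaining balls lie within $CL^{-\kappa}$ of finitely many critical points. Under A3, (4.5) shows that those which contribute lie within $\tilde O(L^{-\kappa})$ of $\mathcal Z$. In both cases their total volume is $\tilde O(L^{-\kappa})$.

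By Lemma 3.6, each of them contributes $\tilde O((\eta_BL)^d)$. Their total contribution is therefore $\tilde O(L^{d-\kappa})$. This proves Proposition 4.2 and completes the proofs of Theorems 2 and 3. ∎
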